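\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\J}{\mathbf{J}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Analyticity and crossings of line defects]{Analyticity and crossings of line defects in liquid crystals with variable degree of orientation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Away from a discrete set, the defect set of a minimizer of the modified Ericksen energy is a real analytic curve. The tangent map at every defect is unique, the arcs meeting at a crossing have distinct tangent rays, and there are no crossings once the elastic constant $k$ exceeds an absolute constant.
\end{abstract}

\maketitle

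\section{Introduction}

\subsection{The Ericksen model and related works}

In Ericksen's theory \cite{E}, a nematic liquid crystal in a domain $\Omega\subset\R^3$ is described by a degree of orientation $s\ge0$ and a director $n$. With one elastic constant for the director and no potential, the energy is
\begin{equation}\label{energy}
\int_\Omega k|\nabla s|^2+s^2|\nabla n|^2\,dx .
\end{equation}
Lin \cite{L} interpreted \eqref{energy} as the Dirichlet energy of a map $u$ into a cone and proved that minimizers are H\"older continuous. In the modified model of Hardt and Lin \cite{HL}, the director takes values in $\mathbf{RP}^2$, the target is a cone $\mathbf D_k$ over $\mathbf{RP}^2$, and the \emph{defect set} $\Z=u^{-1}\{0\}$ can contain curves. We assume $k>1$ throughout.

Alper, Hardt and Lin \cite{AHL} proved that $\Z$ is locally a finite union of points and H\"older continuous curves with finitely many crossings. Alper showed that these curves have finite length \cite{A1}. He also proved that tangent maps are unique when the domain is planar \cite{A2}, and noted there that in three dimensions the uniqueness of the axis of a tangent map is open. To our knowledge these are the strongest results available. In particular, the curves were not known to be $C^1$.

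More is known for $k=1$, where $u$ is a two-valued harmonic function. There the branch set is $C^{1,\tau}$ near points of frequency $1/2$ by Krummel and Wickramasekera \cite{KW}, and analytic by Krummel \cite{Kr}. Li, Parise and Zhang \cite{LPZ} treat $\mathbf Z_2$-harmonic spinors. In these problems the equation is linear away from the branch set, which is not so for $k>1$. For the Landau--de Gennes model, Canevari \cite{C} proved that line defects converge, as the elastic constant vanishes, to segments that meet in even numbers.

\subsection{The main result and an overview}

We prove the following for every minimizer of \eqref{energy}. The precise statements are Theorem \ref{main} and Corollary \ref{cor}.
\begin{enumerate}[(i)]
\item Outside a discrete subset of $\Omega$, the defect set is an embedded \emph{real analytic} curve.
\item The tangent map at every defect is \emph{unique}. The arcs issuing from a defect are $C^1$ up to that point, and their tangent rays are distinct.
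\item There is an absolute constant $k_0$ such that \emph{no crossings} occur for $k\ge k_0$.
\end{enumerate}
Statements (i) and (ii) hold for all $k>1$. The constant $k_0$ is not explicit. We do not decide whether crossings occur for $1<k<k_0$, or whether two arcs can meet at a point where their union is not analytic. The first question appears delicate. At $k=1$ the homogeneous $\mathbf Z_2$-harmonic $1$-forms of Taubes and Wu \cite{TW} branch along four or more rays, and such forms minimize energy by \cite{LPZ}.

Section \ref{prelim} recalls the facts we use from \cite{AHL}. Section \ref{jacobi} proves a Liouville theorem for the linearized system and derives Schauder estimates from it by Simon's scaling method \cite{S3}. In Section \ref{regular} the same theorem gives excess decay, in the spirit of \cite{S2,KW}. We then straighten the defect by a partial hodograph transform, as in \cite{Kr,LPZ}, and obtain analyticity by Angenent's parameter trick \cite{An}, which was used for the thin obstacle problem in \cite{KRS}. Section \ref{tangent} extends Simon's \L ojasiewicz inequality \cite{S1} to links with moving point defects. Section \ref{large} shows that for large $k$ a crossing can be reconnected with less energy. Section \ref{structure} proves the main theorem.

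\section{Preliminaries}\label{prelim}

We identify $\mathbf D_k$ with $\R^3/\{\pm1\}$ by writing its points as $u=sn$. Thus $|u|=s$, and $|u-v|$ is the smaller of the Euclidean norms of $u\pm v$. A subscript $k$ refers to the cone metric $k\,ds^2+s^2dn^2$. A \emph{minimizer} is a map $u\not\equiv0$ that minimizes \eqref{energy} on compact subsets of its domain. We write $x=(z,t)\in\mathbf C\times\R$ and $z=re^{i\theta}$, and put
\[
\alpha=\frac1{2\sqrt k}\in\Big(0,\frac12\Big),\qquad P_0(z,t)=r^\alpha\Big(\cos\frac\theta2,\sin\frac\theta2,0\Big).
\]
A map is \emph{cylindrical} if it arises from $P_0$ by a rigid motion of the domain, a rotation of the target and multiplication by a positive constant. Its \emph{axis} is its zero set. Let
\[
H(b;\rho)=\int_{\partial B_\rho(b)}|u|_k^2,\qquad N(b;\rho)=\frac{\rho}{H(b;\rho)}\int_{B_\rho(b)}|\nabla u|_k^2 .
\]
The next lemma collects results of \cite{L,HL} and \cite[Sections 2 and 3]{AHL}.

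\begin{lemma}\label{known}
Let $u$ be a minimizer.
\begin{enumerate}[(a)]
\item $u$ is continuous and $\dim\Z\le1$. Off $\Z$, $u$ is analytic and $k\Delta s=s|\nabla n|^2$. The tensor $T_{ij}=|\nabla u|_k^2\delta_{ij}-2\langle\partial_iu,\partial_ju\rangle_k$ is divergence free.
\item For almost every $\rho$ we have $(\log\rho^{-2}H)'=2N/\rho$ and
\[
N'=\frac2{\rho H}\int_{\partial B_\rho(b)}|(x-b)\cdot\nabla u-Nu|_k^2,\qquad \int_{\partial B_\rho(b)}|\nabla_{\rm tan}u|_k^2\ge \frac{N(N+1)}{\rho^2}H .
\]
The limit $N(b)=N(b;0^+)$ is upper semicontinuous in $b$.
\item A sequence of minimizers that is locally bounded in $L^2$ subconverges, locally uniformly and in $H^1_{loc}$, to a minimizer or to $0$. For $b\in\Z$, the normalized maps $u(b+\rho x)$ subconverge as $\rho\to0$ to homogeneous minimizers of degree $N(b)>0$, called tangent maps.
\item The zero set of a homogeneous minimizer of positive degree consists of the origin and $2m\ge0$ rays. Every tangent map at a nonzero point of these rays is cylindrical. If $m\ge1$, the degree is at least $\alpha$, with equality only for cylindrical maps.
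\end{enumerate}
\end{lemma}

The inequality in (b) follows from the monotonicity formula for the energy and the Cauchy--Schwarz inequality. By (c) and (d), a zero with $N(b)<\alpha$ is isolated. By (a), $s$ is subharmonic, so (b) gives, with an absolute constant $C$,
\begin{equation}\label{growth}
s(x)\le C|x-y|^\alpha\sup_{B_2(y)}s\quad\text{in }B_1(y),\qquad\text{whenever }N(y)\ge\alpha .
\end{equation}
We call a defect \emph{regular} if one of its tangent maps is cylindrical.

Where $n$ is not vertical, write $n=(\cos\chi\,e^{i\varphi},\sin\chi)$ and
\[
w=s^{1/\alpha}e^{2i\varphi}=e^{\sigma+i\vartheta}.
\]
Reversing $n$ fixes $w$ and reverses $\chi$. The map $P_0$ is given by $w=z$, $\chi=0$, and for nearby maps $\chi$ is antiperiodic in $\theta$. The cone metric is
\begin{equation}\label{metric}
\tfrac14e^{2\alpha\sigma}\big(d\sigma^2+\cos^2\chi\,d\vartheta^2+4\,d\chi^2\big),
\end{equation}
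and the Euler--Lagrange equations are
\begin{equation}\label{EL}
\begin{aligned}
&\Delta\sigma+\alpha\big(|\nabla\sigma|^2-\cos^2\chi|\nabla\vartheta|^2-4|\nabla\chi|^2\big)=0,\\
&\Delta\vartheta+2(\alpha\nabla\sigma-\tan\chi\nabla\chi)\cdot\nabla\vartheta=0,\\
&\Delta\chi+2\alpha\nabla\sigma\cdot\nabla\chi+\tfrac14\sin\chi\cos\chi|\nabla\vartheta|^2=0 .
\end{aligned}
\end{equation}
Away from zeros, interior elliptic estimates bound all derivatives of the difference of two nearby solutions by its $L^2$ norm. We use this freely. Linearizing \eqref{EL} at $P_0$, with $w=z+F$ and $V=(F,\chi)$, gives $LV=0$, where
\[
LV=\Big(r\Delta F+2(\alpha-1)\big(F_r+\tfrac irF_\theta\big),\ \ r^2\Delta\chi+2\alpha r\chi_r+\tfrac14\chi\Big).
\]
The cylindrical maps form an eight-dimensional manifold. Its tangent space at $P_0$ is
\[
\mathcal K=\big\{\big(\xi_1+\xi_2t+\xi_3z,\ \operatorname{Re}(\xi_4e^{i\theta/2})\big):\ \xi_1,\dots,\xi_4\in\mathbf C\big\}.
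\]

We also need the \emph{iteration lemma} \cite[Chapter V, Lemma 3.1]{G}. If $\Phi\ge0$ is bounded, $\lambda<1$, and $\Phi(R)\le\lambda\Phi(R')+A(R'-R)^{-M}$ for $R_0\le R<R'\le R_1$, then $\Phi(R_0)\le C(\lambda,M)A(R_1-R_0)^{-M}$.

\section{Jacobi Fields}\label{jacobi}

A \emph{profile} is a pair $(\xi_1+\xi_2t+rf(\theta),\ \chi(\theta))$. Let $Q=\{\frac14<r<1,\ |t|<1\}$ and
\[
V^{t_0,\rho}(x)=(\rho^{-1}F,\chi)\big((0,t_0)+\rho x\big),\qquad [V]_{t_0,\rho}=\inf_{\text{profiles }V_0}\|V^{t_0,\rho}-V_0\|_{C^{3,1/2}(Q)} .
\]

\begin{lemma}\label{liouville}
Let $0<\nu<1$. Suppose $LV=0$ in $\{r>0\}$ and $[V]_{t_0,\rho}\le C\max(1,\rho)^\nu$ for all $t_0,\rho$. Suppose also that the mean $F_0$ of $F$ over $\theta$ satisfies
\begin{equation}\label{force}
r^{2\alpha-1}\partial_rF_0\to0\quad\text{in }\mathcal D'(\R)\text{ as }r\to0 .
\end{equation}
Then $V\in\mathcal K$. If $[V]_{t_0,\rho}\le C\rho^\nu$ with $\nu>1-2\alpha$, then \eqref{force} is automatic.
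\end{lemma}

\begin{proof}
We use the following principle. Suppose $G_{rr}+\frac brG_r+G_{tt}=\frac c{r^2}G$ in $\{r>0\}$, and that $r^{\gamma_-}$, $r^{\gamma_+}$ solve this equation, with $\gamma_-<\gamma_+$. If $\sup_t|G|$ is locally bounded, is $o(r^{\gamma_-})$ at $0$ and is $o(r^{\gamma_+})$ at $\infty$, then $G=0$. Indeed, $G/(r^{\gamma_-}+r^{\gamma_+})$ solves an equation with no zeroth order term, and the maximum principle for bounded solutions in strips applies.

Expand $F=\sum_{j\in\mathbf Z}F_je^{ij\theta}$ and $\chi=\sum_{j\in\frac12+\mathbf Z}\chi_je^{ij\theta}$. Each of the functions $g=F_j/r$ and $g=\chi_j$ solves
\begin{equation}\label{mode}
g_{rr}+\frac{1+2\alpha}rg_r+g_{tt}=\frac c{r^2}g,
\end{equation}
with $c=(j-1)(j-1+2\alpha)$ and $c=j^2-\frac14$ respectively. Leave $F_0$ aside for now. For the other modes the hypothesis gives $r|\nabla g|+r^2|\nabla^2g|\le C\max(1,r)^\nu$, and since $\alpha<\frac12$, either $c\ge1+2\alpha$ or $c=0$.

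If $c\ge1+2\alpha$, then \eqref{mode} gives $|g|\le C\max(1,r)^\nu$. The roots of $\gamma^2+2\alpha\gamma=c$ satisfy $\gamma_-<0$ and $\gamma_+\ge1$, so $g=0$.

The case $c=0$ occurs for $F_1$ and $\chi_{\pm1/2}$. Here $G=r^{1+2\alpha}g_r$ solves $G_{rr}-\frac{1+2\alpha}rG_r+G_{tt}=0$, with exponents $0$ and $2+2\alpha$, and $|G|\le Cr^{2\alpha}\max(1,r)^\nu$. Hence $G=0$ and $g$ is affine in $t$. The bound on $rg_t$ for large $r$ makes $g$ constant.

Finally $g=F_0$ solves $g_{rr}+\frac{2\alpha-1}rg_r+g_{tt}=0$, and $r|\nabla^2g|\le C\max(1,r)^\nu$. As $2\alpha\ne1$, the equation gives $|g_r|\le C\max(1,r)^\nu$. Under the stronger hypothesis it gives $|g_r|\le Cr^\nu$, which proves the last assertion. Convolve $g$ in $t$ with a test function $\zeta$ and put $G=r^{2\alpha-1}g_r*\zeta$. Then $G_{rr}+\frac{1-2\alpha}rG_r+G_{tt}=0$, with exponents $0$ and $2\alpha$, and $|G|\le Cr^{2\alpha-1+\nu}$ for $r\ge1$. For $r\le1$ the function
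\[
g_{tt}*\zeta=g_{tt}(1,\cdot)*\zeta-\int_r^1g_r*\zeta''\,dr
\]
is bounded, so $|G_r|\le Cr^{2\alpha-1}$. With \eqref{force} this gives $|G|\le Cr^{2\alpha}$. Thus $G=0$, and $F_0=\xi_1+\xi_2t$.
\end{proof}

Fix $\mu\in(1-2\alpha,1)$ and let $U_R=\{r<R,\ |t|<R\}$. Let $X$ be the Banach space of pairs $V$ that vanish outside $U_4$ and have finite norm
\[
\|V\|_X=\sup_{t_0,\rho}\rho^{-\mu}[V]_{t_0,\rho}.
\]
For functions $h$, periodic or antiperiodic in $\theta$, put $h^{t_0,\rho}(x)=h((0,t_0)+\rho x)$, and let $Y$ be the space defined by the norm
\[
\|h\|_Y=\sup_{t_0,\rho}\Big(\|h^{t_0,\rho}\|_{C^{1,1/2}(Q)}+\rho^{-\mu}\inf_{h_0=h_0(\theta)}\|h^{t_0,\rho}-h_0\|_{C^{1,1/2}(Q)}\Big).
\]
This is a Banach algebra containing $C_c^\infty(\R^3)$ and the smooth functions of $\theta$. Multiplication by a smooth function is bounded on $X$.

Comparing nearly optimal profiles at consecutive dyadic scales shows that each $V\in X$ has at each $t_0$ a \emph{limit profile} $V_0$, with
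\begin{equation}\label{limitprofile}
\|(V-V_0)^{t_0,\rho}\|_{C^{3,1/2}(Q)}\le C\rho^\mu\|V\|_X\quad\text{for all }\rho>0 .
\end{equation}
Since $V$ vanishes for $r>4$, the coefficients of $V_0$ are bounded by $C\|V\|_X$. Define
\[
\J V=(\nabla F,\ r\nabla^2F,\ \chi,\ r\nabla\chi,\ r^2\nabla^2\chi),\qquad \J'V=(F,\ r\nabla F,\ r\chi,\ r^2\nabla\chi).
\]
For a profile, $\J V_0$ depends only on $\theta$. Hence $\|\J V\|_Y+\|\J'V\|_Y\le C\|V\|_X$. Note that $LV$ is a linear function of $\J V$ with coefficients depending on $\theta$.

\begin{lemma}\label{schauder}
For $V\in X$ we have $\|V\|_X\le C\|LV\|_Y$.
\end{lemma}

\begin{proof}
Suppose $\|V_j\|_X=1$ and $\|LV_j\|_Y\to0$. Choose $t_j,\rho_j$ with $[V_j]_{t_j,\rho_j}\ge\frac12\rho_j^\mu$, let $V_{0,j}$ be the limit profile at $t_j$, and put $W_j=\rho_j^{-\mu}(V_j-V_{0,j})^{t_j,\rho_j}$. Then $[W_j]_{t,\rho}\le\rho^\mu$ for all $t,\rho$, and $[W_j]_{0,1}\ge\frac12$. By \eqref{limitprofile}, $W_j$ is locally bounded in $C^{3,1/2}$ on $\{r>0\}$.

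The function $LV_{0,j}$ of $\theta$ is the limit of $(LV_j)^{t_j,\rho}$ as $\rho\to0$, so it differs from $(LV_j)^{t_j,\rho}$ by at most $C\rho^\mu\|LV_j\|_Y$ in $C^{1,1/2}(Q)$. Hence $LW_j\to0$ in $C^{1,1/2}_{loc}$. By interior Schauder estimates, a subsequence converges in $C^{3,1/2}_{loc}$ to a solution of $LW=0$. Lemma \ref{liouville} shows that $W$ is a profile, contradicting $[W]_{0,1}\ge\frac12$.
\end{proof}

\begin{lemma}\label{interior}
There is $\epsilon_1>0$ with the following property. Suppose $W=(F,\chi)\in X$ satisfies $LW=B\cdot(\J W,F)$ in $U_1$, where $\|B\|_Y\le\epsilon_1$. Then $W$ agrees in $U_{1/2}$ with an element of $X$ of norm at most $C\|(F,r\chi)\|_{L^2(U_1)}$.
\end{lemma}

\begin{proof}
For every element $W$ of $X$ and $0<\lambda<1$ we have, for a fixed $M$,
\begin{equation}\label{interp}
\|\J'W\|_Y\le\lambda\|W\|_X+C\lambda^{-M}\|(F,r\chi)\|_{L^2}.
\end{equation}
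Indeed, at scales $\rho\le\rho_0$ the function $(\J'W)^{t_0,\rho}$ is within $C\rho\|W\|_X$ of a constant. These scales therefore contribute at most $C\rho_0^{1-\mu}\|W\|_X$ beyond the contribution of the scale $\rho_0$. At scales $\rho\ge\rho_0$, interpolate $C^{2,1/2}$ between $C^{3,1/2}$ and $L^2$.

Let $\Phi(R)$ be the infimum of the norms of elements of $X$ that agree with $W$ in $U_R$. For $\frac12\le R<R'\le1$, take cutoffs $\eta,\tilde\eta$ supported in $U_{R'}$, with $\eta=1$ on $U_R$ and $\tilde\eta=1$ on the support of $\eta$. The commutator $\J(\eta W)-\eta\J W$ involves only $\J'(\tilde\eta W)$. Applying Lemma \ref{schauder} to $\eta W$ and absorbing the term with $B$ gives, after enlarging $M$,
\[
\Phi(R)\le C(R'-R)^{-M}\|\J'(\tilde\eta W)\|_Y,\qquad \|\tilde\eta W\|_X\le C(R'-R)^{-M}\Phi(R').
\]
By \eqref{interp}, $\Phi(R)\le\frac12\Phi(R')+C(R'-R)^{-M'}\|(F,r\chi)\|_{L^2(U_1)}$. The iteration lemma concludes the proof.
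\end{proof}

\section{Regular Defects}\label{regular}

We call $u$ \emph{$\delta$-flat} if it is a minimizer in $B_{1/\delta}$ and $|u-P_0|\le\delta$ there. At a regular defect, $u$ can be made $\delta$-flat for any $\delta$ by rescaling, rotating and normalizing.

\begin{lemma}\label{flat}
For every $\epsilon>0$ there is $\delta>0$ such that the following holds for $\delta$-flat $u$, $y\in\Z\cap B_{20}$ and $\rho\le20$. We have $N(y)\ge\alpha$, and there is a cylindrical $P$ with axis through $y$ such that $|u-P|\le\epsilon\sup_{B_\rho(y)}|P|$ in $B_\rho(y)$. The set $\Z\cap B_\rho(y)$ lies within $\epsilon\rho$ of the axis, and each point of the axis in $B_{\rho/2}(y)$ lies within $\epsilon\rho$ of $\Z$.
\end{lemma}

\begin{proof}
Let $\Z_*$ be the closed set of zeros with $N\ge\alpha$. As in \cite[Section 4]{AHL}, we have:

$(*)$ If $P$ is cylindrical and $|u-P|<\frac12|P|$ on the boundary of a disk normal to its axis and centered on it, then the disk meets $\Z_*$.

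Otherwise the disk contains only finitely many zeros, all isolated. Pushing it off them contracts the boundary loop of $n$, which is nontrivial in $\mathbf{RP}^2$.

Let $u_j$ be $\delta_j$-flat with $\delta_j\to0$, and let $y_j\in\Z_*(u_j)\cap B_{30}$. Then $N(y_j;60)\to\alpha$, so $N(y_j;\rho)\to\alpha$ uniformly for $\rho\le60$. Let $\Lambda_j(\rho)$ be the infimum of $\sup_{B_\rho(y_j)}|u_j-P|/\sup_{B_\rho(y_j)}|P|$ over cylindrical $P$ with axis through $y_j$. It is continuous in $\rho$, and $\Lambda_j(30)\to0$.

Suppose $\Lambda_j$ does not tend to $0$ uniformly on $(0,30]$. Along a subsequence, $\Lambda_j(\rho_j)$ then equals a small fixed $\epsilon'>0$ for some $\rho_j$. The rescalings at $(y_j,\rho_j)$ subconverge to a homogeneous minimizer of degree $\alpha$ at relative distance $\epsilon'$ from the cylindrical maps. By $(*)$ it has a ray of zeros, so it is cylindrical by Lemma \ref{known}(d), a contradiction.

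Together with $(*)$, this proves the lemma for $y\in\Z_*\cap B_{30}$, with $\Z_*$ in place of $\Z$ in the last assertion. Suppose $x\in(\Z\setminus\Z_*)\cap B_{20}$, and let $y$ be a nearest point of $\Z_*$. By $(*)$, $\rho=|x-y|$ is small. The conclusion in $B_{3\rho}(y)$ puts $x$ within $6\epsilon\rho$ of $\Z_*$, which is impossible for $\epsilon<\frac16$.
\end{proof}

Say that a cylindrical $P$ \emph{fits} $u$ in $B_\rho(y)$ with error $\epsilon$ if its axis passes within $\rho/100$ of $y$, and $|u-P|\le\epsilon|P|$ at all points of $B_\rho(y)$ at distance at least $\rho/100$ from the axis. Let $\omega(y,\rho)$ be the infimum of such errors.

By analyticity, a cylindrical map or an element of $\mathcal K$ is determined by its restriction to any ball. Compactness therefore gives the following \emph{comparison of fits}. Suppose $P,P'$ fit $u$ with a small error $\epsilon$ in $B_\rho(y)$ and $B_{\rho'}(y')$, where $\rho/2\le\rho'\le2\rho$ and $|y-y'|\le\rho/2$. Then their amplitudes differ by a factor $1+O(\epsilon)$, their orientations in domain and target by $O(\epsilon)$, and their axes near $y$ by $O(\epsilon\rho)$.

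\begin{lemma}\label{decay}
Let $0<\nu<1$. For every $\epsilon>0$ there is $\delta>0$ such that every $\delta$-flat $u$ satisfies $\omega(y,\rho)\le\epsilon\rho^\nu$ for $y\in\Z\cap B_{10}$ and $\rho\le10$.
\end{lemma}

\begin{proof}
Suppose this fails for $\delta_j$-flat maps $u_j$ with $\delta_j\to0$. Put $D(y)=20-|y|$. For small enough $\lambda_j>0$, the finite number
\[
M_j=\sup\Big\{\frac{\omega(y,\rho)}{\lambda_j+(\rho/D(y))^\nu}:\ y\in\Z_j\cap B_{20},\ \rho\le D(y)\Big\}
\]
exceeds $\epsilon$. Choose $(y_j,\rho_j)$ where the quotient exceeds $M_j/2$, and let $\epsilon_j=\omega(y_j,\rho_j)>0$. Lemma \ref{flat} gives $\epsilon_j\to0$, so $K_j=D(y_j)/2\rho_j\to\infty$. After rescaling by $\rho_j$ and normalizing, we have $\omega(y_j,1)=\epsilon_j$, the map $P_0$ fits $u_j$ in $B_1(y_j)$ with error $2\epsilon_j$, the point $y_j$ has $t=0$, and
\begin{equation}\label{selected}
\omega(y,\rho)\le4\epsilon_j\max(1,\rho)^\nu\quad\text{for }y\in\Z_j\cap B_{K_j}(y_j),\ \rho\le K_j .
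\end{equation}
By Lemma \ref{flat}, $y_j\to0$, $u_j\to P_0$ locally uniformly, and $\Z_j$ converges locally to the $t$-axis.

Fix $t_0,\rho$ and take zeros $y\to(0,t_0)$. By \eqref{selected} and finitely many comparisons of fits, the fit in $B_{4\rho}(y)$ differs from $P_0$ by $O(\epsilon_j)$. Hence $\epsilon_j^{-1}(w_j-z,\chi_j)$ subconverges smoothly on $\{r>0\}$ to a solution $V$ of $LV=0$. The fits converge in the same sense to elements of $\mathcal K$, so $[V]_{t_0,\rho}\le C\max(1,\rho)^\nu$.

We check \eqref{force}. For a horizontal unit vector $e\in\mathbf C$, a test function $\zeta(t)$ and small $r_0$, Lemma \ref{known}(a) gives
\begin{equation}\label{flux}
\int_{\{r=r_0\}}\zeta\,T(\partial_r,e)=\int_{\{r<r_0\}}\zeta'\,T(\partial_t,e).
\end{equation}
By \eqref{metric}, on $\{r=r_0\}$ we have $T(\partial_r,e)=-|w|^{2\alpha-2}\operatorname{Re}(w_z\overline{w_{\bar z}}\,e^{i\theta}e)+O(\epsilon_j^2)$. So the left side of \eqref{flux}, divided by $\epsilon_j$, tends to
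\[
-\pi\int\zeta\,r_0^{2\alpha-1}\operatorname{Re}\big(\overline{\partial_rF_0}\,e\big)\,dt .
\]

For the right side, let $d=\dist(x,\Z_j)$ and let $y$ be a nearest zero. By Lemma \ref{flat}, the fit in $B_{2d}(y)$ controls $u_j$ near $x$. Comparing fits at the scales $2d,4d,\dots,1$ shows that its axis makes an angle at most $C\epsilon_j|\log d|$ with the $t$-axis. With \eqref{growth} and \eqref{selected} this gives
\[
|\nabla u_j|\le Cd^{\alpha-1},\qquad|\partial_tu_j|\le C\epsilon_j|\log d|\,d^{\alpha-1}.
\]
By Lemma \ref{flat}, for a small fixed $\lambda$ and large $j$, each set $\Z_j\cap B_\rho(y)$ is covered by $C/\lambda\le\lambda^{-1-\alpha}$ balls of radius $\lambda\rho$ centered on $\Z_j$. Iterating, $\{d<\rho\}$ has local volume at most $C\rho^{2-\alpha}$. Summing over dyadic values of $d$ bounds the right side of \eqref{flux} by $C\epsilon_jr_0^\alpha|\log r_0|$. This proves \eqref{force}.

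By Lemma \ref{liouville}, $V\in\mathcal K$. So there are cylindrical maps that fit $u_j$ in $B_1(y_j)$ with error $o(\epsilon_j)$, contradicting $\omega(y_j,1)=\epsilon_j$.
\end{proof}

In the next lemma we allow a change of coordinates, which is needed in Section \ref{tangent}.

\begin{lemma}\label{hodograph}
Let $\mu\le\nu<1$ and $\epsilon>0$. There is $\delta>0$ with the following property. Let $u$ be $\delta$-flat, let the map $\Xi$ and the function $A$ be within $\delta$ of the identity and of $1$ in $C^6(B_{10})$, and put $\tilde u=A\cdot u\circ\Xi$.
\begin{enumerate}[(a)]
\item Every zero of $u$ in $B_{10}$ is regular. At each zero $y\in B_7$ of $\tilde u$ there is a map $\tilde P_y$, homogeneous of degree $\alpha$ about $y$ and invariant along a nearly vertical line through $y$, such that
\[
|\nabla^l(\tilde u-\tilde P_y)|\le\epsilon|x-y|^{\alpha+\nu-l},\qquad 0\le l\le5,
\]
at points $x\in B_6$ whose distance from that line is at least $|x-y|/20$.
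\item For $\tilde u$, the map $(z,t)\mapsto(w,t)$ is bi-Lipschitz on $B_5$. Write its inverse as $z=w-F(w,t)$, and regard $\chi$ as a function of $(w,t)$. Then $V=(F,\chi)$ agrees in $U_2$ with some $V^*\in X$ that vanishes outside $U_3$ and has $\|V^*\|_X\le\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{decay} with a small $\epsilon'$. By the comparison of fits, the fits at a zero converge as $\rho\to0$, at the rate $\epsilon'\rho^\nu$, to a cylindrical map close to $P_0$ whose axis contains that zero. This limit is a tangent map up to normalization. Composing it with the affine approximation of $\Xi$ at $y$ and multiplying by $A(y)$ gives $\tilde P_y$. Interior estimates now yield (a).

The $w$-coordinate of $\tilde P_y$ has the form $W(z-\xi_1-\xi_2t)$, where $\xi_1,\xi_2$ are small and $W$ is $1$-homogeneous and close to the identity. Applying (a) at the zero nearest to a given point shows that $\chi$ and $\nabla(w-z)$ are uniformly small off the zero set. Since $w$ is continuous and the zero set has dimension at most $1$, the function $w-z$ has a small Lipschitz constant. This proves the first claim of (b), and shows that each level of $t$ contains exactly one zero.

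The inverse of $W$ is $1$-homogeneous, so the transform of $\tilde P_y$ is a profile. By (a) and the inverse function theorem, $[V]_{t_0,\rho}\le C\epsilon'\rho^\nu$ for the scales $\rho\le1$ over $U_3$. Also $V$ is small at unit scale. Multiplying by a cutoff gives $V^*$.
\end{proof}

We call $V$ the \emph{hodograph transform}, and in its domain $(r,\theta)$ denote the polar coordinates of $w$. Take $\Xi=id$ and $A=1$. Combine the first two equations of \eqref{EL} into one complex equation and multiply it by $rw$. Multiply the third equation by $r^2$. By the chain rule the system becomes
\begin{equation}\label{nonlinear}
\mathcal F(\theta,\J V)=0,
\end{equation}
where $\mathcal F$ is analytic near $\J V=0$, vanishes there, and has linear part $LV$. As $Y$ is a Banach algebra, $\mathcal F$ defines an analytic map from a neighborhood of $0\in X$ to $Y$.

\begin{lemma}\label{abstract}
Let $G(\lambda,V)$ be an analytic map from a neighborhood of $0\in\R\times X$ to $Y$, with $\|D_VG(0,0)W\|\ge2c\|W\|$ for some $c>0$. There is $\epsilon>0$ such that if $\|V_\lambda\|<\epsilon$ and $G(\lambda,V_\lambda)$ is constant for $\lambda$ near $0$, then $\lambda\mapsto V_\lambda$ is analytic near $0$.
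\end{lemma}

\begin{proof}
For small $\epsilon$ we have $\|G(\lambda,V)-G(\lambda,V')\|\ge c\|V-V'\|$ on the $2\epsilon$-ball. In particular $V_\lambda=V_0+O(\lambda)$, and $\mathcal A=D_VG(0,V_0)$ is bounded below by $c$, so it has closed range.

Suppose $V_\lambda=S_\lambda+O(\lambda^j)$, where $S_\lambda$ is a polynomial of degree less than $j$. Then $G(\lambda,S_\lambda)=G(0,V_0)+\lambda^jb_j+O(\lambda^{j+1})$, and $\mathcal A(V_\lambda-S_\lambda)=-\lambda^jb_j+O(\lambda^{j+1})$. Hence $b_j=-\mathcal Aa_j$ for some $a_j$ with $\|a_j\|\le\|b_j\|/c$, and $V_\lambda=S_\lambda+\lambda^ja_j+O(\lambda^{j+1})$.

Let $G_{il}$ be the Taylor coefficients of $G$ at $(0,V_0)$. By induction, $\|a_j\|$ is at most the $j$th Taylor coefficient of the analytic solution $y(\lambda)$, $y(0)=0$, of $cy=\sum\|G_{il}\|\lambda^iy^l$, where the sum omits $(i,l)=(0,0)$ and $(0,1)$. So $V_0+\sum a_j\lambda^j$ converges for small $\lambda$. It solves the same equation as $V_\lambda$, and therefore equals $V_\lambda$.
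\end{proof}

\begin{lemma}\label{analytic}
Near a regular defect, $\Z$ is an embedded real analytic arc of regular defects.
\end{lemma}

\begin{proof}
We may assume that the defect is $0$ and that Lemma \ref{hodograph} applies with a small $\epsilon$. Then $\Z$ is the graph $z=-F(0,t)$, and $h=\mathcal F(\theta,\J V^*)$ vanishes in $U_2$. Take $\psi\in C_c^\infty(U_1)$ equal to $1$ near $0$, and put
\[
\Psi_\lambda(w,t)=(w,t+\lambda\psi(w,t)),\qquad V_\lambda=V^*\circ\Psi_\lambda .
\]
At scale $\rho$, the composition of a profile with $\Psi_\lambda$ differs from a profile by $O(\rho)$. So \eqref{limitprofile} gives $\|V_\lambda\|_X\le C\epsilon$.

By the chain rule, $(\J V^*)\circ\Psi_\lambda=M_\lambda\J V_\lambda$, where $M_\lambda$ is a matrix over $Y$, analytic in $\lambda$, with $M_0=I$. Therefore $\mathcal F(\theta,M_\lambda\J V_\lambda)=h\circ\Psi_\lambda=h$. By Lemmas \ref{schauder} and \ref{abstract}, $\lambda\mapsto V_\lambda\in X$ is analytic. The value of its first component at the origin is $F(0,\lambda)$, which is thus analytic in $\lambda$.
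\end{proof}

\section{Tangent Maps}\label{tangent}

Fix a homogeneous minimizer $v=|x|^ac_0(x/|x|)$ with $a>0$, and let $p_1,\dots,p_{2m}$ be the zeros of $c_0$ on $\mathbf S^2$. Constants in this section may depend on $v$. For maps $c$ on $\mathbf S^2$ put
\[
\begin{aligned}
\mathcal W(c)&=\int_{\mathbf S^2}|\nabla c|^2+(k-1)\big|\nabla|c|\big|^2-ka(a+1)|c|^2,\\
\mathcal M(c)&=\Delta c+(k-1)\frac{c}{|c|}\Delta|c|+ka(a+1)c .
\end{aligned}
\]
Then $\mathcal M(c)$ is the Euler--Lagrange expression of $|x|^ac(x/|x|)$ on $\mathbf S^2$. In particular $\mathcal M(c_0)=0$.

Regard $c_0$ as a section of $\mathcal L\otimes\R^3$, where $\mathcal L$ is a flat real line bundle over $\mathbf S^2\setminus\{p_i\}$. Let $E^l_\gamma$ be the Banach space of locally $C^{l,1/2}$ sections that have the form
\[
r^\gamma\big(f_0(\theta)+f_1\big)
\]
in geodesic polar coordinates about each $p_i$. Here $f_0\in C^{l,1/2}$, and $f_1=O(r^\mu)$ in the scale-invariant $C^{l,1/2}$ norms on dyadic annuli. By Lemmas \ref{known}(d) and \ref{hodograph}(a), $c_0\in E^2_\alpha$, and its leading term at $p_i$ is a cross-section of a cylindrical map.

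For small $\xi=(\xi_i)$ with $\xi_i\in p_i^\perp$, let $\Phi_\xi(x)$ be the image of $x$ under the rotation with rotation vector $\sum\eta_i(x)\xi_i$. The $\eta_i$ are cutoffs with disjoint supports, equal to $1$ near $p_i$. Thus $\Phi_\xi$ is a diffeomorphism of $\mathbf S^2$ and a rotation near each $p_i$.

\begin{lemma}\label{loj}
There is $\beta\in(0,\frac12]$ such that for small $(\xi,f)\in\R^{4m}\times E^2_\alpha$, the map $c=(c_0+f)\circ\Phi_\xi^{-1}$ satisfies
\[
|\mathcal W(c)|^{1-\beta}\le C\|\mathcal M(c)\circ\Phi_\xi\|_{E^0_{\alpha-2}} .
\]
\end{lemma}

\begin{proof}
Regard $\mathcal W$ and $\mathcal M\circ\Phi_\xi$, written simply $\mathcal M$, as functions of $(\xi,f)$. They are the same expressions evaluated at $c_0+f$ in the pulled-back metric, which is round near each $p_i$. Since $|c_0|$ is comparable to $r^\alpha$ and $r^{2\alpha-2}$ is integrable, both are analytic. Integration by parts gives $D_f\mathcal W\cdot\dot f=-2\int\mathcal M\cdot\dot f$, the boundary terms being $O(r^{2\alpha})$. In particular $\mathcal W(c_0)=0$ and $\|D_f\mathcal W\|\le C\|\mathcal M\|$.

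We claim that also $|D_\xi\mathcal W|\le C\|\mathcal M\|$. Such a derivative is the variation of $\mathcal W$ along a vector field $\mathbf v$ that is Killing near the zeros of $c$. It equals $\int S:\nabla\mathbf v$, where the stress tensor $S$ satisfies $|\operatorname{div}S|=2|\mathcal M\cdot\nabla c|$ and $\operatorname{div}S$ is a constant multiple of $\mathcal M\cdot\nabla c$. Integrating by parts, it suffices to bound the flux $q(r)$ of $S\mathbf v$ through a circle of fixed small radius about a zero. The expansions of $c$ and of $\mathcal M$ give
\[
q(r)=q_0r^{2\alpha-1}+O(r^{2\alpha-1+\mu}),\qquad q'(r)=q_1r^{2\alpha-2}+O\big(\|\mathcal M\|r^{2\alpha-2+\mu}\big),
\]
with $|q_1|\le C\|\mathcal M\|$. Since $2\alpha-1<0<2\alpha-1+\mu$, the first formula shows that no constant appears on integrating the second. So $|q(r)|\le C\|\mathcal M\|r^{2\alpha-1}$, which proves the claim.

Next, $D_f\mathcal M(0):E^2_\alpha\to E^0_{\alpha-2}$ is Fredholm. On the leading terms $f_0$ it induces elliptic operators on circles. On sections with $f_0=0$ we use the following theorem \cite{LM,MP}. An elliptic operator on a manifold with cylindrical ends, whose coefficients converge exponentially to translation-invariant ones, is Fredholm between weighted H\"older spaces if the weight is not the real part of an indicial root. Here the limiting operator is the $t$-independent part of $L$, up to invertible factors. By \eqref{mode} its roots are $\alpha+\gamma$ with $\gamma^2+2\alpha\gamma=c$. They are real, and the only $\gamma$ in $(0,1)$ is $1-2\alpha$. So the weight $\alpha+\mu$ is allowed.

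The rest follows \cite{S1}. Let $\zeta$ be a projection of $(\xi,f)$ to the kernel of $D\mathcal M(0)$, and let $y$ be a projection of $\mathcal M$ to its range. By the inverse function theorem, $(\zeta,y)$ are analytic coordinates. Since $\|y\|\le C\|\mathcal M\|$, we have $\|\mathcal M(\zeta,\lambda y)\|\le C\|\mathcal M(\zeta,y)\|$ for $0\le\lambda\le1$. As $\|D\mathcal W\|\le C\|\mathcal M\|$, it follows that
\[
|\mathcal W(\zeta,y)-\mathcal W(\zeta,0)|\le C\|\mathcal M(\zeta,y)\|^2,\qquad|\nabla_\zeta\mathcal W(\zeta,0)|\le C\|\mathcal M(\zeta,y)\| .
\]
The finite-dimensional \L ojasiewicz inequality $|\mathcal W(\zeta,0)|^{1-\beta}\le C|\nabla_\zeta\mathcal W(\zeta,0)|$ finishes the proof.
\end{proof}

\begin{lemma}\label{annulus}
There is $\epsilon>0$ with the following property. Let $u$ be a minimizer in $B_8$ with $|u-v|\le\epsilon$ and $N(0)=a$, and put $\Theta=\|x\cdot\nabla u-au\|_{L^2(B_4\setminus B_{1/4})}$. Then $\Z\cap\{\frac12\le|x|\le2\}$ consists of $2m$ disjoint arcs $\tau\mapsto e^\tau p_i(\tau)$ of regular defects, with $p_i(\tau)\in\mathbf S^2$. Moreover
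\[
|p_i'(\tau)|\le C\Theta,\qquad (N(0;1)-a)^{1-\beta}\le C\Theta .
\]
\end{lemma}

\begin{proof}
Let $c_\tau(x)=e^{-a\tau}u(e^\tau x)$ for $x\in\mathbf S^2$, and fix $|\tau|\le\log2$. Consider one $p_i$, and rotate so that $p_i=e_3$. Let $\Sigma:\mathbf C\to\mathbf S^2$ be an inverse stereographic projection with $\Sigma(0)=e_3$ and $d\Sigma(0)=id$. We first fix a small $\kappa$ and then take $\epsilon$ small. After a rotation and a normalization of the target, $u(e^\tau(e_3+\kappa x))$ is $\delta$-flat. Lemma \ref{hodograph} applies with $\nu>\mu$ and
\[
\Xi(z,t)=\kappa^{-1}\big(e^{\kappa t}\Sigma(\kappa z)-e_3\big),\qquad A=e^{-a\kappa t}.
\]
The resulting map $\tilde u$ is $c_{\tau+\kappa t}(\Sigma(\kappa z))$, up to the same normalization. As $u$ has no zeros in the annulus away from the rays of $v$, this gives the description of $\Z$.

It also shows that $c_\tau=(c_0+f)\circ\Phi_\xi^{-1}$, with $c_0+f$ bounded in the analogue of $E^2_\alpha$ having exponent $\nu$ and more derivatives. That space embeds compactly in $E^2_\alpha$. Hence $(\xi,f)\to0$ as $\epsilon\to0$, and Lemma \ref{loj} applies to $c_\tau$.

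We claim that the right side in Lemma \ref{loj} is at most $C\Theta$. By the equation for $u$, the expression $\mathcal M(c_\tau)$ is a combination of terms, each containing a derivative of $c_\tau$ in $\tau$. The field $x\cdot\nabla u-au$ solves the linearized system. So away from the $p_i$ the claim follows from interior estimates.

Near $p_i$, let $V$ be the hodograph transform of $\tilde u$. The equations for $\tilde u$ arise from \eqref{EL} by using the metric $dt^2+(1+\kappa^2|z|^2/4)^{-2}|dz|^2$, adding $\kappa\partial_t$ to its Laplacian, and adding $a\kappa/\alpha$ to $\partial_t\sigma$. So \eqref{nonlinear} becomes
\begin{equation}\label{conical}
\mathcal F\big(\theta,\J V;\kappa r,\kappa(w-F)\big)=0,
\end{equation}
where $\mathcal F$ is analytic and reduces to \eqref{nonlinear} when the last two arguments vanish. Equation \eqref{conical} does not contain $t$ explicitly. Hence the difference quotients of $V^*$ in $t$ satisfy the hypothesis of Lemma \ref{interior}. The chain rule gives $|F_t|+r|\chi_t|\le C|\partial_t\tilde u|$ at corresponding points, so their $L^2$ norms are at most $C\Theta$. Passing to the limit, $\J'(\partial_tV)$ agrees in $U_{1/2}$ with an element of $Y$ of norm at most $C\Theta$. In particular $|F_t(0,0)|\le C\Theta$, which gives $|p_i'|\le C\Theta$.

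The entries of $\J V$ that contain a $t$-derivative are entries of $\J'(\partial_tV)$. Setting them to zero in \eqref{conical} therefore produces a function of norm at most $C\Theta$ in $Y$. At $t=0$ this function is the left side of \eqref{conical} for the homogeneous extension of $c_\tau$. So it equals $r^{2-\alpha}\mathcal M(c_\tau)$, up to an invertible matrix depending analytically on $\theta$, $\chi$ and $\kappa z$. Finally we return to the variable $z$. The map $w(z)$ is a $1$-homogeneous map about the zero, up to a relative error $O(r^\mu)$ with derivatives. Composition with it preserves the form of the expansion at the cost of one derivative, which $Y$ provides. This proves the claim.

Thus $|\mathcal W(c_\tau)|^{1-\beta}\le C\Theta$. For almost every $\tau\in(0,\log2)$, Lemma \ref{known}(b) gives
\[
\mathcal W(c_\tau)\ge(N(0;e^\tau)-a)\int_{\mathbf S^2}|c_\tau|_k^2\ge C^{-1}(N(0;1)-a).\qedhere
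\]
\end{proof}

\section{Homogeneous Minimizers for Large $k$}\label{large}

Constants in this section are independent of $k$. We begin with a version for line fields of the averaged projection of Hardt, Kinderlehrer and Lin \cite{HKL}.

\begin{lemma}\label{project}
Let $\mathcal L$ be a flat real line bundle over an open set. Let $n,\tilde n$ be smooth unit sections of $\mathcal L\otimes\R^3$, let $0\le\eta\le1$ be smooth, and let $s$ be a bounded function. There is a unit section $\hat n$, equal to $n$ on $\{\eta=0\}$ and to $\tilde n$ on $\{\eta=1\}$, with
\[
\int_{\{0<\eta<1\}}s^2|\nabla\hat n|^2\le C\int_{\{0<\eta<1\}}s^2\big(|\nabla n|^2+|\nabla\tilde n|^2+|\nabla\eta|^2\big).
\]
\end{lemma}

\begin{proof}
Put $f=(1-\eta)n+\eta\tilde n$. For a $3\times3$ matrix $M$ with $|M|\le\frac12$, let $\hat n$ be the point where the ray from $M\tilde n$ through $f$ meets the unit sphere. This construction commutes with a change of sign, and $\hat n=f$ where $|f|=1$. By Sard's theorem, for almost every $M$ it is smooth off a discrete set. Moreover $|\nabla\hat n|\le C(|\nabla f|+|\nabla\tilde n|)/|f-M\tilde n|$. The average of $|f-M\tilde n|^{-2}$ over $M$ is bounded by an absolute constant, so a suitable $M$ exists.
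\end{proof}

Let $\Gamma$ be a finite union of segments with an even number meeting at each vertex. Orient it as a cycle, and let $\phi$ be the multivalued potential of its Biot--Savart field, with period $2\pi$ around each edge. Put $n_\Gamma=(\cos\frac\phi2,\sin\frac\phi2,0)$. Then
\begin{equation}\label{reference}
|\nabla n_\Gamma|\le\frac{C}{\dist(\cdot,\Gamma)},\qquad |\nabla n_\Gamma|\le\frac1{2\dist(\cdot,\Gamma)}+C'\ \text{ near interior points of edges}.
\end{equation}
Here $C$ depends on the number of edges, and $C'$ also on the distance to the other edges. We apply this in a fixed ball to unions of rays, closing them up far outside the ball.

In a simply connected open set, the first homology of the complement of $\Gamma$ is generated by small circles around the edges. By Lemma \ref{known}(d), the director of a homogeneous minimizer changes sign around each ray. So in any such set where $\Gamma=\Z$, the directors $n$ and $n_\Gamma$ are sections of the same bundle. We write $d_\Gamma=\min(1,\dist(\cdot,\Gamma))$ and $d=d_\Z$.

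\begin{lemma}\label{harmonic}
Let $k_j\to\infty$, and let $u_j$ be minimizers on $\R^3$, each homogeneous about some point and vanishing on some ray. Suppose that on every ball both $s_j$ and the number of rays of zeros meeting the ball are bounded. Then along a subsequence $s_j$ converges in $L^2_{loc}$ to a constant $c$, and $\max_{\overline B}s_j\to c$ for every ball $B$.

Moreover, fix a ball $B$, let $h$ be harmonic in $B$ with $h=s$ on $\partial B$, and let $g=h-s\ge0$. Then, omitting the index $j$,
\begin{equation}\label{bounds}
\int_Bk|\nabla g|^2+s^2|\nabla n|^2\le C\sqrt k,\qquad\text{and}\qquad k\int_Bg^2\le C\quad\text{if }c>0 .
\end{equation}
\end{lemma}

\begin{proof}
On each ball, \eqref{growth} gives $s\le C_0d^\alpha$, and $\int d^{2\alpha-2}\le C/\alpha=2C\sqrt k$. Hence $\int s^2|\nabla n_\Z|^2\le C\sqrt k$.

Let $\Phi(R)=\int_{B_R}s^2|\nabla n|^2$. Keep $s$ fixed, and use Lemma \ref{project} to replace $n$ by $n_\Z$ in $B_R$, with a transition in $B_{R'}\setminus B_R$. Minimality gives
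\[
\Phi(R)\le C\big(\Phi(R')-\Phi(R)\big)+C\sqrt k+C(R'-R)^{-2}.
\]
Adding $C\Phi(R)$ to both sides and using the iteration lemma, we get $\Phi(R)\le C\sqrt k$ for every fixed $R$.

Now make the same replacement with $B\subset B_R$, and also replace $s$ in $B$ by $\min(h,C_0d^\alpha)$. Since $k\alpha^2=\frac14$, minimality gives $k\int_B|\nabla s|^2\le k\int_B|\nabla h|^2+C\sqrt k$. This is the first bound in \eqref{bounds}. So $s-h\to0$ in $H^1(B)$, and a subsequence of $s_j$ converges to a nonnegative harmonic function on $\R^3$, which is a constant $c$. Then $h\to c$ locally smoothly in $B$. As $s\le h$ and $B$ is arbitrary, the maxima converge to $c$.

Finally, the nonnegative measure $\Delta s=-\Delta g$ satisfies
\[
\int_Bh\,\Delta s=\int_Bg\,\Delta s+\int_Bs\,\Delta s=\int_B|\nabla g|^2+\frac1k\int_Bs^2|\nabla n|^2\le\frac C{\sqrt k}.
\]
If $c>0$, applying this in a larger ball shows that $\Delta s$ has mass at most $C/\sqrt k$ in $B$. The Green function of $B$ is uniformly square integrable, so $\|g\|_{L^2(B)}\le C/\sqrt k$.
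\end{proof}

\begin{lemma}\label{angle}
For every $\epsilon>0$ there is $k(\epsilon)$ such that for $k\ge k(\epsilon)$, any two rays of zeros of a homogeneous minimizer make an angle greater than $\pi-\epsilon$.
\end{lemma}

\begin{proof}
Suppose $k_j\to\infty$ and that $v_j$ is a homogeneous minimizer of degree $a_j$, whose smallest angle between rays is $\delta_j\le\pi-\epsilon$. Let this angle be attained at $q_j,q_j'\in\mathbf S^2$, and put $\ell_j=\min(\delta_j,1/a_j)$. We pass to subsequences freely.

\emph{Step 1: choice of scale.} Suppose first that $\ell_j$ is bounded below. Normalize $v_j$ so that $\max_{\overline B_1}s_j=1$, and call it $u_j$. Lemma \ref{harmonic} applies with $c=1$, and $\Z_j$ converges to a finite union $\Z$ of distinct rays.

Suppose instead that $\ell_j\to0$. For $p\in\mathbf S^2$ let $M_j(p)$ be the maximum of $|v_j|$ on $\overline B_{\ell_j}(p)$. Choose $p_j$ maximizing $M_j(p)e^{-\dist(p,q_j)/\ell_j}$, with the geodesic distance, and put $u_j(x)=v_j(p_j+\ell_jx)/M_j(p_j)$. The choice of $p_j$ and the bound $a_j\ell_j\le1$ make $u_j$ locally bounded. Since $\ell_j\le\delta_j$, boundedly many rays meet each ball. So Lemma \ref{harmonic} applies, with $c=1$.

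The convergence of the maxima has two consequences. First, $\dist(p_j,q_j)/\ell_j\to0$, because otherwise moving $p_j$ towards $q_j$ would increase the maximized quantity. Second, $(1+\ell_j)^{a_j}\to1$ by homogeneity, so $\ell_j=\delta_j$ for large $j$. Thus $\Z_j$ converges to a union $\Z$ of parallel lines at mutual distances at least $1$. One passes through $0$ and another is at distance $1$ from it.

\emph{Step 2: a shorter graph.} In the first case, delete the parts in $B_1$ of the rays through $q_j$ and $q_j'$, and add the chord between these points. In the second case, delete from the two corresponding rays the pieces of length $4$ centered at the images of $q_j$ and $q_j'$, and join the ends by two short chords. The chords meet no other ray, because the angle $\delta_j$ is minimal. The resulting graph $\Gamma_j$ has even valence and agrees with $\Z_j$ outside $B_3$. Its limit $\Gamma$ satisfies
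\begin{equation}\label{shorter}
\mathcal H^1(\Gamma\cap B_R)<\mathcal H^1(\Z\cap B_R)\qquad\text{for }R>3 .
\end{equation}

\emph{Step 3: upper bound.} Take $h,g$ for the ball $B_{10}$. By \eqref{bounds}, the measures $k^{-1/2}(k|\nabla g|^2+s^2|\nabla n|^2+d^{2\alpha-2})\,dx$ converge weakly to a finite measure $\mathfrak m$. Choose $R\in(5,6)$ with $\mathfrak m(\partial B_R)=0$, and let $S=B_{R+2\lambda}\setminus B_R$ for small $\lambda$. In $S$ we have $d_{\Gamma_j}=d$.

Define a competitor $\hat s\hat n$ as follows. In the outer half of $S$, keep $s$ and pass from $n$ to $n_{\Gamma_j}$ by Lemma \ref{project}. In the inner half, keep $n_{\Gamma_j}$ and interpolate with a cutoff from $s$ to $hd^\alpha$. In $B_R$ use $h\,d_{\Gamma_j}^\alpha n_{\Gamma_j}$.

Put $\hat g=h-\hat s$. Since $h$ is harmonic, $\int|\nabla\hat s|^2-|\nabla s|^2=\int|\nabla\hat g|^2-|\nabla g|^2$. We have $k\int(1-d_{\Gamma_j}^\alpha)^2\le C$, $k\int g^2\le C$ and $\hat s\le Cd^\alpha$ in $S$. Hence
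\[
\limsup\frac1{\sqrt k}\int_Sk|\nabla\hat g|^2+\hat s^2|\nabla\hat n|^2\le C\,\mathfrak m(\overline S).
\]
In $B_R$ the measures $k^{-1/2}d_{\Gamma_j}^{2\alpha-2}dx$ converge to $2\pi\mathcal H^1|_\Gamma$. By \eqref{reference}, along the edges each of $k|\nabla\hat g|^2$ and $\hat s^2|\nabla\hat n|^2$ is at most $\frac14d_{\Gamma_j}^{2\alpha-2}$ to leading order. Small balls about the vertices contribute in proportion to their radii. Using minimality, and letting $j\to\infty$ and then $\lambda\to0$, we obtain
\begin{equation}\label{upper}
\limsup\frac1{\sqrt k}\int_{B_R}k|\nabla g|^2+s^2|\nabla n|^2\le\pi\,\mathcal H^1(\Gamma\cap B_R).
\end{equation}

\emph{Step 4: lower bound.} Fix a small $\epsilon'>0$. Take disjoint thin tubes in $B_R$ around pieces of the rays, covering all but $\epsilon'$ of the length of $\Z_j\cap B_R$. Since $g\to0$ in $H^1$, all normal disks except a set of vanishing measure contain a circle about their center on which $g\le\epsilon'$. At the center, $g=h\ge1-\epsilon'$.

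By Sard's theorem, for almost every $\gamma\in(\epsilon',1-\epsilon')$ the level set $\{g=\gamma\}$ in such a disk contains a closed curve around the center. On this curve $s\ge1-\epsilon'-\gamma$, and $n$ is a noncontractible loop in $\mathbf{RP}^2$, so it has length at least $\pi$. By the coarea formula on the disk,
\[
\int k|\nabla g|^2+s^2|\nabla n|^2\ge2\sqrt k\int s|\nabla g||\nabla n|\ge\pi\sqrt k\,(1-2\epsilon')^2 .
\]
Integrating along the tubes and letting $\epsilon'\to0$ shows that the left side of \eqref{upper} is at least $\pi\mathcal H^1(\Z\cap B_R)$. This contradicts \eqref{shorter}.
\end{proof}

\section{Structure of defects}\label{structure}

\begin{theorem}\label{main}
Let $k>1$, let $u:\Omega\to\mathbf D_k$ be a minimizer, and let $b\in\Z$ and $a=N(b)$.
\begin{enumerate}[(a)]
\item As $\rho\to0$, the maps $\rho^{-a}u(b+\rho x)$ converge locally uniformly and in $H^1_{loc}$ to a nonzero homogeneous minimizer $v$.
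\item Let $p_1,\dots,p_{2m}$ be the zeros of $v$ on $\mathbf S^2$. For small $R$, the set $\Z\cap B_R(b)\setminus\{b\}$ consists of $2m$ disjoint real analytic arcs of regular defects. The $i$th arc is $C^1$ up to $b$, where its tangent ray has direction $p_i$.
\item If $v$ is cylindrical, then $\Z$ is a single real analytic arc through $b$.
\item If $k\ge k(\epsilon)$ with $\epsilon\le\pi/3$, then $m\le1$. If $m=1$, the two arcs meet at an angle greater than $\pi-\epsilon$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $b=0$, let $v$ be any tangent map, and take $\epsilon$ and $\beta$ from Lemmas \ref{annulus} and \ref{loj}. By Lemma \ref{known}(b) and (c) there is $\epsilon'>0$ with the following property. For small $\rho$, any multiple of $u(\rho x)$ that is within $\epsilon'$ of $v$ in $L^2(B_4\setminus B_1)$ is within $\epsilon$ of $v$ uniformly in $B_8$.

Choose a very small $\rho_0$ and a multiple $u_0$ of $u(\rho_0x)$ that is within $\epsilon'/2$ of $v$ in $L^2(B_4\setminus B_1)$. Put
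\[
u_j(x)=4^{ja}u_0(4^{-j}x),\qquad E_j=N(0;4^{-j}\rho_0)-a\ge0,
\]
and let $\Theta_j$ be the quantity $\Theta$ for $u_j$. Integrating along rays gives
\begin{equation}\label{step}
\|u_{j+1}-u_j\|_{L^2(B_4\setminus B_1)}\le C\Theta_j .
\end{equation}

As long as $u_j$ stays within $\epsilon'$ of $v$, Lemmas \ref{annulus} and \ref{known}(b) give
\[
E_j^{1-\beta}\le C\Theta_j,\qquad\Theta_j^2\le C(E_{j-1}-E_{j+1})+CE_{j-1}^2 .
\]
Now $E_{j-1}\le CE_j^\beta\Theta_j+(E_{j-1}-E_{j+1})$, and the $E_j$ are small. Absorbing, we get $\Theta_j^2\le C(E_{j-1}-E_{j+1})$. It follows that
\begin{equation}\label{telescope}
\Theta_j\le C\big(E_{j-1}^\beta-E_{j+1}^\beta\big).
\end{equation}
Indeed, if $E_{j+1}\ge E_{j-1}/2$, then $\Theta_jE_{j-1}^{1-\beta}\le C\Theta_j^2\le CE_{j-1}^{1-\beta}(E_{j-1}^\beta-E_{j+1}^\beta)$. Otherwise $\Theta_j\le CE_{j-1}^{1/2}\le CE_{j-1}^\beta$, and $E_{j-1}^\beta$ is comparable to $E_{j-1}^\beta-E_{j+1}^\beta$.

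The sum of the right sides of \eqref{telescope} is at most $CE_{-1}^\beta$, which is as small as we wish. By \eqref{step} and induction, all $u_j$ stay within $\epsilon'$ of $v$, and $\sum\Theta_j<\infty$. So $u_j$ converges in $L^2(B_4\setminus B_1)$ to a nonzero limit. By Lemma \ref{known}(c), the limit is homogeneous of degree $a$, and the convergence is locally uniform and in $H^1_{loc}$. By homogeneity it holds along all scales $\rho\to0$. The limit is a positive multiple of $v$, which proves (a).

Lemma \ref{annulus} applies to every $u_j$. So near $0$ the set $\Z\setminus\{0\}$ consists of $2m$ disjoint arcs $\rho\mapsto\rho\,p_i(\log\rho)$ of regular defects, which are analytic by Lemma \ref{analytic}. As $\tau\to-\infty$ we have $p_i(\tau)\to p_i$ by (a), and $p_i'(\tau)\to0$ because $\Theta_j\to0$. The velocity $p_i(\tau)+p_i'(\tau)$ of the arc therefore tends to $p_i$. This proves (b).

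Part (c) is Lemma \ref{analytic}. Part (d) follows from Lemma \ref{angle}, since among any three rays there are two that make an angle of at most $2\pi/3$.
\end{proof}

By (b), the defects that are not regular form a discrete subset of $\Omega$. With $k_0=k(\pi/3)$ we obtain the main result.

\begin{corollary}\label{cor}
Let $k>1$ and let $u:\Omega\to\mathbf D_k$ be a minimizer. Locally, its defect set is a finite union of points and embedded $C^1$ arcs. These arcs are real analytic except possibly at their endpoints, and they meet only at endpoints, with distinct tangent rays. If $k\ge k_0$, the defect set is a disjoint union of isolated points and embedded curves, with no crossings.
\end{corollary}

\end{document}
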